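\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title[Stein's method with bespoke distances]{Stein's method with bespoke distances: strong approximation of discrete log-gases by the Airy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the discrete-to-continuous comparison of Stein operators from one variable to log-gases with a growing number $N$ of particles. For every $\beta>0$ we couple a lattice log-gas with the Airy$_\beta$ process so that the first $cN$ particles from a soft edge are all within $(\log N)^C$ lattice steps of their continuous counterparts. Only the logarithm can be improved. In particular, the extreme particle converges to the Tracy--Widom law at the optimal rate $N^{-1/3}$, up to logarithms. For Plancherel and Jack--Plancherel partitions of $n$ we approximate all but an arbitrarily small proportion of the rows simultaneously, with error $(\log n)^C$. The proof rests on a new maximum principle for partial sums, which takes the place of the Stein factors.
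\end{abstract}
\maketitle

\section{Introduction and main results}

Let $W_1$ denote the Wasserstein distance. Building on \cite{GR}, Germain and Swan \cite{GS} bound $W_1$ between a discrete and a continuous law on the line by matching their Stein operators with a ``bespoke'' discrete derivative. When its weights lie in $[0,1]$, the distance is of the order of one lattice step. Their binomial, Poisson, negative binomial and hypergeometric examples are the one-particle cases of the Krawtchouk, Charlier, Meixner and Hahn ensembles, which describe random tilings, growth models and partitions \cite{Joh}. We show that an error of the order of one lattice step persists, up to logarithms, when the number of particles tends to infinity, and that it holds for a positive proportion of the particles at once.

\medskip
\noindent\textbf{Assumption.} Fix $\beta,\theta>0$ and $A,B$ with $B-A>\theta$. Let $A_N=AN+O(1)$ and $B_N=BN+O(1)$ be such that $B_N-A_N-\theta(N-1)$ is an integer. The random vector $X$ takes values in the set of $x\in[A_N,B_N]^N$ for which $x_1-A_N$ and all $x_{i+1}-x_i-\theta$ are nonnegative integers. Its mass function is
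\begin{equation}\label{gas}
p(x)\propto\prod_{i<j}w(x_j-x_i)\prod_ie^{-\beta V_N(x_i)} .
\end{equation}

(i) The function $w$ is continuous and positive on $[\theta,\infty)$, and $w(r+1)>w(r)$. On some half-plane $\operatorname{Re}r>r_0$, the function $\log w(r)-\beta\log r$ is analytic and $O(|r|^{-2})$.

(ii) The function $V_N$ is $C^2$, with $|V_N''(t)|\le C/(1+\operatorname{dist}(t,\{A_N,B_N\}))$. For some continuous $V$ on $[A,B]$, we have $V_N(t)=NV(t/N)+O(\log N)$ uniformly where both sides are defined.

Let $\mu$ minimize $\int V\,d\mu-\frac12\iint\log|t-t'|\,d\mu\,d\mu$ among probability measures on $[A,B]$ with density at most $1/\theta$. It is characterized as follows \cite{DS}. For a suitable constant, $\V(t)=V(t)-\int\log|t-t'|\mu(dt')-\mathrm{const}$ is nonnegative a.e.\ where the density is below $1/\theta$, and nonpositive a.e.\ where the density is positive.

(iii) The point $E=\min\operatorname{supp}\mu$ is a soft edge: $E>A$, $\V>0$ on $[A,E)$, and just to the right of $E$ the density is $h(t)\sqrt{t-E}$, with $h$ analytic at $E$ and $h(E)>0$. On a fixed complex disc around $E$, the functions $V$ and $V_N(N\,\cdot)$ are analytic and the estimate $V_N(Nz)=NV(z)+O(\log N)$ holds.
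\medskip

Condition (i) covers the lattice Coulomb gas, where $\theta=1$ and $w(r)=r^\beta$. It also covers the discrete $\beta$-ensembles of \cite{BGG}, where $\beta=2\theta$ and
\begin{equation}\label{jackw}
w(r)=\frac{\Gamma(r+1)\Gamma(r+\theta)}{\Gamma(r)\Gamma(r+1-\theta)}.
\end{equation}
The potential need not be convex, and $\mu$ may have several bands and saturated regions.

The continuous target is the spectrum $\Lambda_1<\Lambda_2<\cdots$ of the stochastic Airy operator with parameter $\beta$. We use the following facts from \cite{RRV}. Consider the Gaussian $\beta$-ensemble, that is, the Lebesgue density \eqref{gas} on $x_1<\dots<x_N$ with $w(r)=r^\beta$ and $V_N(t)=t^2/4N$. The sequence $N^{-1/3}(x_i+2N)$ converges to $(\Lambda_i)$ in finite-dimensional distributions. The variable $\mathrm{TW}_\beta=-\Lambda_1$ is nondegenerate and has all moments.

Let $Q$ be the quantile function of $\mu$, with $Q(0)=E$ and $Q(t)=Q(1)$ for $t>1$. Put $\sigma=(\pi h(E))^{-2/3}$ and
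\[
T(u)=Q\Big(\frac{2}{3\pi}u^{3/2}\Big)\quad(u\ge0),\qquad T(u)=E+\sigma u\quad(u<0).
\]
The map $T$ is smooth on some interval $[0,\varepsilon]$, and $T'(0)=\sigma$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

\begin{theorem}[Coupling at the scale of the mesh]\label{main}
Let $c_0\in(0,1)$ be such that $T$ is Lipschitz on a neighbourhood of $[0,(3\pi c_0/2)^{2/3}]$; every small $c_0$ qualifies. There are couplings of $X$ and $(\Lambda_i)$ under which
\begin{equation}\label{mainb}
\max_{i\le c_0N}\big|X_i-N\,T(N^{-2/3}\Lambda_i)\big|\le(\log N)^{C}\qquad\text{w.o.p.},
\end{equation}
where $C$ is an absolute constant. For large $N$ the same bound holds in expectation.
\end{theorem}

\begin{corollary}\label{cor}
Let $W=(EN-X_1)/(\sigma N^{1/3})$. For large $N$,
\[
\frac{1-o(1)}{4\sigma N^{1/3}}\le W_1(W,\mathrm{TW}_\beta)\le\frac{(\log N)^C}{N^{1/3}} .
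\]
The upper bound also holds in Kolmogorov distance.
\end{corollary}

The lower bound shows that the right side of \eqref{mainb} cannot be replaced by $o(1)$. We do not know whether a logarithm is necessary, and we have not optimized $C$.

The closest earlier result is the edge universality theorem of Guionnet and Huang \cite{GH}. It concerns the interaction \eqref{jackw} with $\beta\ge1$, and a fixed number of particles with indices at most $N^{b}$, $b<1/13$. Its error is $N^{-\chi}$ for an unspecified $\chi>0$. See also \cite{Xu} for Airy limits of Jack processes, and \cite{BH} for a Stein-type characterization of the Airy$_\beta$ process by loop equations. For continuous ensembles, couplings by approximate transport maps were built in \cite{BFG}. Theorem \ref{main} is a strong approximation in the spirit of Koml\'os, Major and Tusn\'ady. To our knowledge it is new even for $\beta=2$.

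The method has two parts. First we smooth $X$ slightly. The Stein operator of the smoothed law turns out to be that of a continuous log-gas in which each pair distance has been altered by a few lattice steps. These \emph{bespoke distances} are our counterpart of the weights of \cite{GS}. Then we prove that such alterations move no particle by more than a few steps (Theorem \ref{comp}). The errors in the individual forces are too large to be bounded one at a time, so their cancellation in partial sums is essential.

Several ingredients are borrowed. We use the generator form of Stein's method \cite{Bar}. Driving two Dyson-type diffusions by the same noise, and studying the parabolic equation for their difference, comes from \cite{BEYY}; see \cite{Bou,LX} for sharp results on the unperturbed equation. Comparing systems of different sizes in this way appears in \cite{Lan}. Our barrier is inspired by the moduli of continuity of \cite{KNV}, and the change of variables by \cite{Shc,BFG}. The rigidity proof follows the pattern of classical discrepancy estimates for Fekete points \cite{AB}.

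\begin{example}[Plancherel measure]\label{ex1}
Define $\Omega(u)=2\cos\vartheta$ when $u^{3/2}=3(\sin\vartheta-\vartheta\cos\vartheta)$ with $\vartheta\in[0,\pi]$. Put $\Omega(u)=2-u$ for $u<0$ and $\Omega(u)=-2$ for $u>(3\pi)^{2/3}$. Let $\lambda$ be the Robinson--Schensted shape of a uniform permutation of $n$ letters, and take $\beta=2$. For each $\varepsilon>0$ there is a coupling with
\[
\max_{i\le(2-\varepsilon)\sqrt n}\big|\lambda_i-i-\sqrt n\,\Omega(n^{-1/3}\Lambda_i)\big|\le(\log n)^C\qquad\text{w.o.p.}
\]
The diagram has about $2\sqrt n$ rows. Convergence of finitely many of them is the theorem of \cite{BDJ,BOO,Joh,Oko}, and fine expansions for $\lambda_1$ are in \cite{Bor}. Proposition \ref{jack} treats every Jack parameter.
\end{example}

\begin{example}[Interacting binomial variables]
Raise the mass function of the symmetric Krawtchouk ensemble on $\{0,\dots,\lfloor BN\rfloor\}$, $B>2$, to any power $\beta/2>0$. The rescaled extreme particle is within $N^{-1/3}(\log N)^C$ of $\mathrm{TW}_\beta$ in $W_1$. See Proposition \ref{kraw}.
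\end{example}

Section \ref{s:comp} states the comparison theorem, and Section \ref{s:besp} constructs the bespoke distances. The comparison theorem is proved in Section \ref{s:factor} and Theorem \ref{main} in Section \ref{s:proof}. Section \ref{s:app} contains the applications. Three a priori estimates are proved in Appendix \ref{app}.

\section{Stein's method with bespoke distances}

\subsection{Notations}
Positive constants $c,C$ may change from line to line and depend on the model, except that exponents of logarithms are absolute. We take $N$ large and put
\[
L=\log N,\qquad m=\lceil L^4\rceil,\qquad g_i=(N/i)^{1/3},\qquad\gamma_i=(3\pi i/2)^{2/3}.
\]
We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le L^Cb$. Let $\mu_N(\cdot)=N\mu(\cdot/N)$ and $\bar x_i=NQ(i/N)$. Near the edge, the spacing of the $\bar x_i$ is of order $g_i$. We will use the elementary bounds
\begin{equation}\label{elem}
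\gamma_j-\gamma_i\asymp(j-i)j^{-1/3},\quad \frac ji\le2(j-i)\quad(i<j),\qquad\sum_{i\le k<j}\frac{j^{2/3}}{(j-i)^2}\le Ck^{2/3}\log(2k).
\end{equation}

The \emph{Gaussian gas} is the Gaussian $\beta$-ensemble conditioned to lie in $[-3N,3N]^N$, an event which holds w.o.p. For it, $\mu$ is the semicircle law, $E=-2$ and $\sigma=1$. The word \emph{gas} means either this law or a lattice law satisfying the Assumption. In both cases
\begin{equation}\label{rep}
\log\frac{w(r+1)}{w(r)}\ge\frac{\beta}{r+C}\ \text{ for all possible distances }r,\qquad(\log w)'(r)=\frac\beta r+O(r^{-3})\ \text{ as }r\to\infty .
\end{equation}
Let $G(z)=\int(z-t)^{-1}\mu(dt)$. Just to the right of $E$ we have $\V=0$, so the boundary values of $G-V'$ are $\mp\ii\pi h(t)\sqrt{t-E}$. Hence, near $E$,
\begin{equation}\label{sqrt}
G(z)-V'(z)=\pi h(z)\sqrt{E-z}.
\end{equation}

\subsection{Comparison of Stein operators}\label{s:comp}
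Let $K$ be a large integer, $n=8K$ and $\delta=K^{-1/3}$. Let $M$ be an integer with $\log^2K\le M\le K^{1/100}$. Here and in Section \ref{s:factor}, ``w.o.p.''\ refers to $K$. Define
\begin{equation}\label{deff}
f(u)=\frac{2\beta\sqrt{\gamma_n}}{\pi}\Big(1-\int_0^1\frac{u\,dt}{\gamma_n-ut^2}\Big),\qquad u<\gamma_n .
\end{equation}
For $0<u<\gamma_n$ this equals $-\frac\beta\pi\,\mathrm{p.v.}\int_0^{\gamma_n}\sqrt t\,(u-t)^{-1}dt$. On $[-\gamma_n/2,\gamma_n/2]$ the function $f$ is concave and $-f'\asymp\delta$.

A smooth positive density $q$ on $\R^n$ has Stein operator $\Delta+\nabla\log q\cdot\nabla$. The next definition describes the operators that we can compare.

\begin{definition}[Bespoke distances]\label{def}
A point $u\in\R^n$ is \emph{good} for $q$ if the following hold.
\begin{enumerate}
\item[(G1)] $|u_i-\gamma_i|\le Mi^{-1/3}$ for all $i\le n$.
\item[(G2)] Among any $M$ consecutive indices $k<n$, more than half satisfy $u_{k+1}-u_k\ge k^{-1/3}/M$.
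\item[(G3)] There are numbers $\rho_{ij}=\rho_{ji}\ge\delta/M$ which, for $i<j$, are nonincreasing in $i$, nondecreasing in $j$, and satisfy $|\rho_{ij}-(u_j-u_i)|\le M\delta$, such that
\[
\Big|\partial_i\log q(u)-\sum_{j\ne i}\frac{\beta\sgn(i-j)}{\rho_{ij}}-f(u_i)\Big|\le M\delta^2\qquad(i\le K).
\]
\end{enumerate}
The density $q$ is \emph{admissible} if $\nabla\log q$ grows at most linearly, $\int|\nabla\log q|^2q\le K^2$, and a point with law $q$ is good w.o.p.
\end{definition}

The $\rho_{ij}$ may depend on $u$ in an arbitrary way, and no convexity is required of $q$.

\begin{theorem}\label{comp}
Random vectors $U,U'$ with admissible densities can be coupled so that $\max_{i\le n}|U_i-U_i'|\le M^{21}\delta$ w.o.p.
\end{theorem}

\subsection{Bespoke distances for a gas}\label{s:besp}
Fix a gas $X$ and an integer $K\in[N/m^{31},N/m^{30}]$. Then $g_n\ge m^{10}/2$. A configuration $x$ is \emph{$r$-rigid} if
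\[
\sup_t\big|\#\{i:x_i\le t\}-\mu_N((-\infty,t])\big|\le r\qquad\text{and}\qquad x_1\ge EN-r^{2/3}N^{1/3}.
\]
The density of $\mu$ at $t$ is at most $C\mu((-\infty,t])^{1/3}$, and is of this order near $E$. So every $m$-rigid $x$ satisfies
\begin{equation}\label{rig}
|x_i-\bar x_i|\le Cmg_i\quad(i\le2n),\qquad x_j-x_i\ge c(j-i)g_j\quad(i+4m\le j\le N).
\end{equation}
The next three lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{l:rig}
The gas is $(m/2)$-rigid w.o.p.
\end{lemma}

\begin{lemma}\label{l:force}
Let $x$ be $m$-rigid and let $I\subset[1,2n]$ be an interval of at most $12m$ indices. Suppose its particles are at distance at least $\eta$ from all the others, where $m\le\eta\le g_{\max I}$. For $i\in I$, the external force
\[
\F_i(t)=\sum_{j\notin I}\sgn(i-j)\,(\log w)'\big(\sgn(i-j)(x_i+t-x_j)\big)-\beta V_N'(x_i+t)
\]
is analytic and bounded by $Cm/\eta$ on the complex disc $|t|\le\eta/2$.
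\end{lemma}

\begin{lemma}\label{l:gap}
W.o.p., the indices $1,\dots,n$ are covered by disjoint consecutive intervals of lengths between $4m$ and $12m$, each containing at most $m/2$ indices $k$ with $X_{k+1}-X_k\le g_k/m^5$.
\end{lemma}

Put $s=m^3$ and $R=m^4$. For $i\le n$ let $Y_i=X_i+sZ_i$, where the $Z_i$ are independent standard normal variables, independent of $X$. Let $P(x,y)$ be the joint density of $(X,Y)$ and $\tilde p$ the density of $Y$. Its score is
\[
S_i(y)=\partial_i\log\tilde p(y)=s^{-2}\,\E[X_i-y_i\mid Y=y].
\]
Let $\A=\A(y)$ be the set of $m$-rigid configurations with $|x_i-y_i|\le sL$ for $i\le n$. Define $\A_0$ in the same way with $m/2$ and $sL/2$. Call $y$ \emph{typical} if
\[
\E\Big[\Big(1+\sum_{i\le n}|X_i-y_i|\Big)1_{\{X\notin\A_0\}}\,\Big|\,Y=y\Big]\le N^{-10}.
\]
By Lemma \ref{l:rig} and Markov's inequality, $Y$ is typical w.o.p. Finally let
\[
\Xi(t)=\beta\int_{\bar x_n}^\infty\frac{\mu_N(dt')}{t-t'}-\beta V'(t/N).
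\]

\begin{proposition}\label{p:score}
Let $y$ be typical, fix $z\in\A(y)$, and put $r_{ij}=|z_i-z_j|+R$. There are positive numbers $\varrho_{ij}=\varrho_{ji}$ such that $\varrho_{ij}=r_{ij}$ for $|i-j|>1$,
\[
0\le r_{k,k+1}-\varrho_{k,k+1}\prec1,\qquad1/\varrho_{k,k+1}\prec1,
\]
and, for $i\le K$,
\begin{equation}\label{score}
S_i(y)=\sum_{j\le n,\,j\neq i}\frac{\beta\sgn(i-j)}{\varrho_{ij}}+\Xi(z_i)+O_\prec(1/N).
\end{equation}
\end{proposition}

\begin{proof}
Write $\langle\cdot\rangle$ for expectation given $Y=y$ and $X\in\A$. Then $S_i=s^{-2}\langle x_i-y_i\rangle+O(N^{-9})$. Every $x\in\A$ satisfies $|x_i-z_i|\le R/100$ for $i\le n$.

Split the indices into \emph{clusters} by cutting wherever $z_{k+1}-z_k>R$. Let $I$ be a cluster meeting $[1,K]$. By \eqref{rig} it has at most $4m$ elements. Lemma \ref{l:force} applies to $I$ and to every $x\in\A$, with $\eta=R/2$. Put $\bar\F_i=\langle\F_i(0)\rangle$.

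\emph{Step 1: moving a whole cluster.} We use a discrete derivative of high order. Let $d=\lceil L\rceil$, let $\Delta^+$ be the forward difference, and define $a_0,\dots,a_d$ by
\[
\sum_{k=0}^da_k\phi(k)=\sum_{k=1}^d\frac{(-1)^{k-1}}k(\Delta^+)^k\phi(0).
\]
Then $\sum a_k=0$ and $\sum|a_k|\le2^{d+1}\le4N$. This expression is the derivative at $0$ of the Lagrange interpolant of $\phi$ at $0,\dots,d$. It therefore differs from $\phi'(0)$ by at most $\sup_{[0,d]}|\phi^{(d+1)}|/(d+1)$.

For $x\in\A$ take $\phi_x(t)=P(x+t1_I,y)/P(x,y)$, extended analytically by formula \eqref{gas}. On the disc $|t|\le4d$,
\[
(\log\phi_x)'(t)=\sum_{i\in I}\Big(\F_i(t)-\frac{x_i+t-y_i}{s^2}\Big)=O(1/m).
\]
So $\phi_x$ is bounded there, and Cauchy's estimate bounds the interpolation error by $C3^{-d}\le C/N$. For $0\le k\le d$ we have $\A+k1_I\supset\A_0$, whence
\[
\langle\phi_x(k)\rangle=\frac{\Pp(X\in\A+k1_I\mid Y=y)}{\Pp(X\in\A\mid Y=y)}=1+O(N^{-10}).
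\]
It follows that $\langle\phi_x'(0)\rangle=O(1/N)$, that is,
\begin{equation}\label{whole}
\sum_{i\in I}(S_i-\bar\F_i)=O(1/N).
\end{equation}

\emph{Step 2: splitting a cluster.} Suppose $k,k+1\in I$, and let $I'=I\cap[1,k]$. We have $\langle P(x-1_{I'},y)/P(x,y)\rangle\le1+2N^{-10}$. Apply Jensen's inequality to the logarithm of this ratio. By \eqref{rep}, and since $\F_i'=O(m/R^2)$ on $[-1,0]$, we get
\[
\sum_{i\in I'}(S_i-\bar\F_i)+\sum_{i\in I',\,j\in I\setminus I'}\frac{\beta}{z_j-z_i+R/2}\le C\Big(\frac m{s^2}+\frac{m^2}{R^2}\Big)\le Cm^{-5}.
\]
Replacing $R/2$ by $R$ decreases every term of the second sum. It decreases the term $(k,k+1)$ by at least $\beta/(6R)$, which exceeds $Cm^{-5}$. Therefore
\[
H_k:=-\sum_{i\in I'}(S_i-\bar\F_i)-\sum_{i\in I',\,j\in I\setminus I'}\frac\beta{r_{ij}}
\]
is nonnegative. Also $H_k\le C$. Put $H_k=0$ when $k=0$ or $k$ ends a cluster. Together with \eqref{whole}, this gives
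\begin{equation}\label{in}
S_i=\bar\F_i+\sum_{j\in I\setminus\{i\}}\frac{\beta\sgn(i-j)}{r_{ij}}+H_{i-1}-H_i+O(1/N),\qquad i\in I.
\end{equation}

\emph{Step 3: absorbing the errors.} For $i,j\le n$ in different clusters, let $\varepsilon_{ij}=\langle(\log w)'(|x_i-x_j|)\rangle-\beta/r_{ij}$. Within a cluster let $\varepsilon_{ij}=0$. By \eqref{rep}, $0\le\varepsilon_{ij}\le CR/r_{ij}^2$.

The particles with index above $n$ are at distance at least $cng_n$ from those of $I$, and $1/(ng_n)\prec1/N$. Their counting function is within $m$ of that of $\mu_N$ restricted to $[\bar x_n,\infty)$. Moreover $V_N'(t)=V'(t/N)+O(L/N)$ near $EN$, by Cauchy's estimate. Integration by parts gives
\begin{equation}\label{out}
\bar\F_i=\sum_{j\le n,\,j\notin I}\sgn(i-j)\Big(\frac\beta{r_{ij}}+\varepsilon_{ij}\Big)+\Xi(z_i)+O_\prec(1/N).
\end{equation}

For $0\le k\le K$ put $J_k=H_k+\sum_{i\le k<j\le n}\varepsilon_{ij}\ge0$. We claim that $J_k\prec r_{k,k+1}^{-2}$. Indeed, $H_k\neq0$ only if $r_{k,k+1}\le2R$. The $O(m^2)$ pairs with $j-i<4m$ have $r_{ij}\ge r_{k,k+1}$. By \eqref{rig} and \eqref{elem}, the other pairs contribute at most $CRL/g_k^2$, while $r_{k,k+1}\le Cmg_k$.

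Define $\beta/\varrho_{k,k+1}=\beta/r_{k,k+1}+J_k$ for $1\le k\le K$, and $\varrho_{ij}=r_{ij}$ for all other pairs. The claim gives the stated bounds on $\varrho_{k,k+1}$. Since $J_{i-1}-J_i=H_{i-1}-H_i+\sum_j\sgn(i-j)\varepsilon_{ij}$, equations \eqref{in} and \eqref{out} give \eqref{score}.
\end{proof}

A change of variables now removes the dependence on $V$. The function $\psi(t)=(\frac{3\pi}2\mu([E,t]))^{2/3}$ extends analytically across $E$, with $\psi'(E)=1/\sigma$. Extend it from a neighbourhood of $E$ to a smooth increasing diffeomorphism of $\R$ which is affine outside a compact set. Let $\Psi(t)=N^{2/3}\psi(t/N)$. Then $\Psi(\bar x_i)=\gamma_i$ for $i\le2n$, $\Psi'\asymp N^{-1/3}$ and $|\Psi''|\le CN^{-4/3}$.

\begin{proposition}\label{p:adm}
The density $q$ of $U=(\Psi(Y_i))_{i\le n}$ is admissible with $M=\lceil L^C\rceil$, for every sufficiently large absolute $C$.
\end{proposition}

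\begin{proof}
With $u_i=\Psi(y_i)$ we have $\partial_i\log q(u)=S_i(y)/\Psi'(y_i)+O(N^{-2/3})$. Linear growth follows because $X$ is bounded, and the integral bound because $\E S_i(Y)^2\le s^{-2}$. W.o.p.\ all $|Y_i-X_i|$ are at most $sL$, and $sL=o(g_n/m^5)$. So (G1) follows from \eqref{rig}, and (G2) from Lemma \ref{l:gap}.

For (G3), take $y,z$ as in Proposition \ref{p:score}. Let $\Psi[t,t']$ be the divided difference of $\Psi$, and set $\rho_{ij}=\varrho_{ij}\Psi[z_i,z_j]$. For $i<j$,
\[
|\rho_{ij}-(u_j-u_i)|\prec N^{-1/3}\le\delta,\qquad1/\rho_{ij}\prec1/\delta .
\]
The function $(t'-t+R)\Psi[t,t']=\Psi(t')-\Psi(t)+R\Psi[t,t']$ decreases in $t$ and increases in $t'$, because $R\sup|\Psi''|=o(N^{-1/3})$. Lowering the distances between neighbours keeps this monotonicity.

Near $(EN,EN)$ the kernel
\[
\mathcal K(t,t')=\frac1{\Psi'(t)(t-t')}-\frac1{\Psi(t)-\Psi(t')}
\]
is analytic and $O(N^{-2/3})$, with first derivatives $O(N^{-5/3})$. We have
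\[
\frac{\sgn(i-j)}{\Psi'(z_i)\varrho_{ij}}=\frac{\sgn(i-j)}{\rho_{ij}}+\frac{|z_i-z_j|}{\varrho_{ij}}\mathcal K(z_i,z_j).
\]
Here $|z_i-z_j|/\varrho_{ij}=1+O_\prec(1/\varrho_{ij})$, and $\sum_j1/\varrho_{ij}\prec1$ by \eqref{rig}. Also $|S_i|\le1$, so $\Psi'(y_i)$ may be replaced by $\Psi'(z_i)$ at a cost $O_\prec(N^{-2/3})$. Thus \eqref{score} and \eqref{rig} give
\[
\partial_i\log q(u)=\sum_{j\neq i}\frac{\beta\sgn(i-j)}{\rho_{ij}}+\Big[\frac{\Xi(t)}{\Psi'(t)}+\beta\int_{EN}^{\bar x_n}\mathcal K(t,t')\mu_N(dt')\Big]_{t=z_i}+O_\prec(N^{-2/3}).
\]
For $t\in(EN,\bar x_n)$ we have $\V'(t/N)=0$, so $\Xi(t)=-\beta\,\mathrm{p.v.}\int_{EN}^{\bar x_n}(t-t')^{-1}\mu_N(dt')$. On this interval $\Psi$ maps $\mu_N$ to $\pi^{-1}\sqrt u\,du$. Hence the bracket equals $f(\Psi(t))$. The identity extends to the left of $EN$ by analyticity. Finally $f(\Psi(z_i))-f(u_i)\prec\delta^2$.
\end{proof}

\subsection{About the Stein factors}\label{s:factor}
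We do not solve a Stein equation. Instead we run the two diffusions generated by the Stein operators and bound the partial sums of their difference.

\begin{proof}[Proof of Theorem \ref{comp}]
Call the densities $q,q'$. On the time interval $[0,K]$, let $u,v$ be stationary solutions of
\[
du=\nabla\log q(u)\,dt+\sqrt2\,d\mathsf B,\qquad dv=\nabla\log q'(v)\,dt+\sqrt2\,d\mathsf B,
\]
with the same Brownian motion $\mathsf B$. The difference $D=u-v$ is $C^1$. A time is \emph{good} if $u(t)$ and $v(t)$ are good for their respective densities.

\emph{Step 1: two events.} By stationarity and the Cauchy--Schwarz and Markov inequalities, w.o.p.\ time $0$ is good and
\begin{equation}\label{bad}
\int_{\text{bad times}}\Big(1+\sum_i|\dot D_i|\Big)dt\le K^{-10}.
\end{equation}
The diffusion $u$ is reversible, so its time reversal solves the same equation with another Brownian motion $\tilde{\mathsf B}$. Subtracting the two equations eliminates the drift, as in \cite{LZ}:
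\[
\sqrt2\,(u(t)-u(t'))=(\mathsf B_t-\mathsf B_{t'})-(\tilde{\mathsf B}_{K-t'}-\tilde{\mathsf B}_{K-t}).
\]
Hence, w.o.p., for all $i$ and all $\tau\in[K^{-2},1]$,
\begin{equation}\label{mod}
|u_i(t)-u_i(t')|\le M\sqrt\tau\qquad\text{whenever }|t-t'|\le\tau,
\end{equation}
and likewise for $v$. On these events the rest of the argument is deterministic.

\emph{Step 2: the equation for $D$.} At a good time let $\rho,\rho'$ be the bespoke distances, and put $c_{ij}=\beta/(\rho_{ij}\rho'_{ij})$. Then, for $i\le K$,
\begin{equation}\label{pde}
\dot D_i=\sum_{j\ne i}c_{ij}(D_j-D_i+\zeta_{ij})-\kappa_iD_i+O(M\delta^2),
\end{equation}
where $\zeta_{ij}=-\zeta_{ji}$, $|\zeta_{ij}|\le2M\delta$, and $c_1\delta\le\kappa_1\le\dots\le\kappa_K$ for a constant $c_1>0$. To obtain $\kappa_i$, note that $\hat u_i=\max_{j\le i}u_j$ is within $M\delta$ of $u_i$ by (G3), and likewise for $v$. Take $\kappa_i=-\int_0^1f'(r\hat u_i+(1-r)\hat v_i)\,dr$, which is nondecreasing in $i$ because $f$ is concave.

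For $i<j$, the coefficient $c_{ij}$ is nondecreasing in $i$ and nonincreasing in $j$. By (G1) and \eqref{elem}, $\rho_{ij}\le CM(j-i)j^{-1/3}$. So
\begin{equation}\label{clow}
c_{ij}\ge cM^{-2}j^{2/3}(j-i)^{-2}\qquad(i<j).
\end{equation}
Call $k$ \emph{open} if $u_{k+1}-u_k$ and $v_{k+1}-v_k$ are both at least $k^{-1/3}/(2M)$. In that case
\[
\rho_{k,k+1}\ge\max\big(k^{-1/3}/(2M)-M\delta,\ \delta/M\big)\ge k^{-1/3}/(4M^3).
\]
For $j-i\ge M^2$, (G1) and \eqref{elem} give $\rho_{ij}\ge c(j-i)j^{-1/3}$. Using the monotonicity of $\rho$ and $\rho'$ for $j-i<M^2$, we obtain
\begin{equation}\label{cup}
c_{ij}\le CM^{10}j^{2/3}(j-i)^{-2}\qquad\text{if some }k\in[i,j)\text{ is open}.
\end{equation}

\emph{Step 3: a corrector for close particles.} The pairs not covered by \eqref{cup} may have very large $c_{ij}$. We build a function that neutralizes them.

Let $\mathcal T_k$ be the set of times at which both $k$th gaps are at least $k^{-1/3}/M$. With $\tau_k=k^{-2/3}M^{-5}$, put
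\[
\alpha_k(t)=\min\big(1,(2-\operatorname{dist}(t,\mathcal T_k)/\tau_k)_+\big).
\]
Then $|\dot\alpha_k|\le M^5k^{2/3}$. By \eqref{mod}, $k$ is open whenever $\alpha_k>0$. By \eqref{bad}, every time is within $2K^{-10}$ of a good time. So, by (G2) for both systems, at every time any $M$ consecutive indices in $[1,n)$ contain one with $\alpha_k=1$.

Let $\chi_k(t)$ solve
\[
(\mathcal L\chi)_k:=2\chi_k-\chi_{k-1}-\chi_{k+1}+\alpha_k\chi_k=2M\delta\quad(0<k<n),\qquad\chi_0=\chi_n=0 .
\]
At a fixed time, let $0=k_0<k_1<\dots$ list $0$, $n$ and the indices with $\alpha_k=1$. Their spacings are at most $M$. For $r\in\{0,2/3\}$ put
\[
P_k=\tfrac12(k-k_l)(k_{l+1}-k)\,k_{l+1}^r+2M^2k^r\qquad(k_l\le k\le k_{l+1}).
\]
Between the nodes, the parabola and the concavity of $k^r$ give $(\mathcal LP)_k\ge k^r$. At an interior node, $(\mathcal LP)_k\ge2M^2k^r-M(k+M)^r\ge k^r$. Also $P_k\le M^3k^r$ for $k\ge1$. Apply the discrete maximum principle to $\chi$ with $r=0$, and to $\mathcal L\dot\chi=-\dot\alpha\chi$ with $r=2/3$. This gives
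\begin{equation}\label{chi}
0\le\chi_k\le2M^4\delta,\qquad|\dot\chi_k|\le2M^{12}\delta k^{2/3}\quad\text{a.e.}
\end{equation}

Write $\chi_i'=\chi_i-\chi_{i-1}$. If no $k\in[i,j)$ is open, then $\alpha$ vanishes on $[i,j)$ and $\chi'_j-\chi'_i=-2M\delta(j-i)\le-2M\delta$. For the other pairs we use \eqref{cup} and \eqref{chi}. With \eqref{elem}, at good times and for every $k\ge1$,
\begin{equation}\label{forcing}
\sum_{i\le k<j}c_{ij}\,(\chi_j'-\chi_i'+2M\delta)_+\le CM^{15}\delta k^{2/3}.
\end{equation}

\emph{Step 4: the maximum principle.} Let $\omega_l=M^{20}\delta\log(en/l)$ and $\lambda(t)=Ke^{-c_1\delta t}$. For $0\le a\le b\le n$ define
\[
\Phi_{a,b}=\sum_{a<i\le b}(D_i-\lambda)-\sum_{l=1}^{b-a}\omega_l-\chi_a-\chi_b,\qquad\Phi=\max_{a\le b}\Phi_{a,b}.
\]
The function $\Phi$ is Lipschitz, $\Phi\ge\Phi_{0,0}=0$, and $\Phi(0)=0$. We claim that $\dot\Phi\le0$ at almost every good time with $\Phi>0$.

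At such a time take a maximizing pair, so that $\dot\Phi=\dot\Phi_{a,b}$. Put $I=(a,b]$ and $\ell=b-a\ge1$. Define
\[
e_i=D_i-\lambda-\omega_{i-a}-\chi_i'\quad(i>a),\qquad\tilde e_i=D_i-\lambda-\omega_{b-i+1}+\chi_i'\quad(i\le b).
\]
These are the increments of $\Phi_{a,b}$ when the right or the left endpoint moves outwards. By maximality, for all $k$ in the relevant ranges,
\begin{equation}\label{abel}
\sum_{i=k}^be_i\ge0,\qquad\sum_{j=b+1}^ke_j\le0,\qquad\sum_{j=a+1}^k\tilde e_j\ge0,\qquad\sum_{i=k}^a\tilde e_i\le0 .
\end{equation}
In particular $e_b\ge0$, so $D_b\ge M^{20}\delta/2$. By (G1) this forces $b\le K$. We may therefore sum \eqref{pde} over $I$. Pairs inside $I$ cancel, and three groups of terms remain.

First, Abel summation with \eqref{abel} gives $\sum_I\kappa_ie_i\ge0$. Hence $\sum_I\kappa_iD_i\ge c_1\delta\ell(\lambda+M^{20}\delta/2)$, and
\[
\sum_{i\in I}\big(-\kappa_iD_i+O(M\delta^2)-\dot\lambda\big)\le0 .
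\]

Second, consider the pairs $i\in I$, $j>b$. By \eqref{abel} and the monotonicity of $c_{ij}$ in each index, $\sum c_{ij}(e_j-e_i)\le0$. Their total contribution is thus at most
\[
\sum_{i\in I,\,j>b}c_{ij}(\omega_{j-a}-\omega_{i-a})+\sum_{i\in I,\,j>b}c_{ij}(\chi_j'-\chi_i'+2M\delta).
\]
The second sum is bounded by \eqref{forcing}. Every term of the first is negative. Keep only the $\ell^2$ terms with $b+\ell<j\le b+2\ell$; these indices exist because $3K\le n$. For them $j-i\le3\ell$ and $\omega_{j-a}-\omega_{i-a}\le-M^{20}\delta\log2$. By \eqref{clow}, the first sum is at most $-cM^{18}\delta b^{2/3}$.

Third, for the pairs $i\le a$, $j\in I$, we similarly have $\sum c_{ij}(\tilde e_i-\tilde e_j)\le0$. Since $\omega_{b-i+1}\le\omega_{b-j+1}$, they contribute at most $\sum c_{ij}(\chi_j'-\chi_i'+2M\delta)\le CM^{15}\delta a^{2/3}$.

Adding these bounds and using \eqref{chi} for $\dot\chi_a$ and $\dot\chi_b$, we get
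\[
\dot\Phi\le(-cM^{18}+CM^{15})\,\delta b^{2/3}<0 .
\]
This proves the claim. At bad times $\dot\Phi\le\sum_i|\dot D_i|+K^3$, so \eqref{bad} gives $\Phi(K)\le K^{-7}$. Taking $(a,b)=(i-1,i)$ yields
\[
D_i(K)\le\omega_1+4M^4\delta+\lambda(K)+K^{-7}\le M^{21}\delta .
\]
Exchanging $u$ and $v$ gives the opposite bound. So $(u(K),v(K))$ is the required coupling.
\end{proof}

\subsection{The bounds and their proofs}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $K(N)=\lfloor N/m^{30}\rfloor$. This value of $K$ is allowed in Section \ref{s:besp} for gases with $N$ or with $2N$ particles. Take two such gases $X,X'$, with maps $\Psi,\Psi'$. W.o.p.\ the smoothing changes each $\Psi(X_i)$ by $O_\prec(N^{-1/3})$. So Proposition \ref{p:adm}, Theorem \ref{comp} and the gluing lemma give a coupling with
\begin{equation}\label{two}
\max_{i\le K(N)}|\Psi(X_i)-\Psi'(X'_i)|\prec N^{-1/3}\qquad\text{w.o.p.}
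\end{equation}
(In this display the prime labels the second gas.)

Let $N_l=2^lN$, and let $\xi^l$ be the Gaussian gas with $N_l$ particles, transformed by its map $\Psi$. Glue the couplings \eqref{two} of $\xi^l$ and $\xi^{l+1}$ for all $l\ge0$. The errors and the failure probabilities are summable. Hence each $\xi_i^l$ converges almost surely as $l\to\infty$. By \cite{RRV} the limit has the law of $(\Lambda_i)$, and we use it to realize that sequence. W.o.p., for all $l$,
\begin{equation}\label{chain}
\max_{i\le K(N_l)}|\Lambda_i-\xi_i^l|\le(\log N_l)^CN_l^{-1/3}.
\end{equation}
Choose $l$ with $N^2\le N_l<2N^2$ and use \eqref{rig} for that gas. This shows that, w.o.p.,
\begin{equation}\label{airyrig}
|\Lambda_i-\gamma_i|\prec i^{-1/3}\qquad(i\le N).
\end{equation}

Now attach the lattice gas $X$ to $\xi^0$ by \eqref{two}. The map $T_N(u)=NT(N^{-2/3}u)$ is $CN^{1/3}$-Lipschitz on the range that concerns us.

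For $i\le K(N)$, \eqref{two} and \eqref{chain} give $|\Psi(X_i)-\Lambda_i|\prec N^{-1/3}$. We have $T_N(\Psi(X_i))=X_i$ if $X_i\ge EN$. Otherwise $T_N(\Psi(X_i))=X_i+O(m^2N^{-1/3})$, by rigidity. This gives \eqref{mainb} for these $i$.

For $K(N)<i\le c_0N$, rigidity gives $T_N(\gamma_{i-2m})\le X_i\le T_N(\gamma_{i+2m})$. By \eqref{airyrig}, $|\gamma_{i\pm2m}-\Lambda_i|\prec N^{-1/3}$. This completes \eqref{mainb}.

The left side of \eqref{mainb} never exceeds $CN(1+|\Lambda_1|)$. The bound in expectation follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $|T(u)-E-\sigma u|\le Cu^2$, Theorem \ref{main} gives $|W+\Lambda_1|\prec N^{-1/3}$, both w.o.p.\ and in expectation. The ordered Gaussian $\beta$-ensemble is log-concave, hence so are its marginals and their limits (as observed in \cite{BK}). Thus $\Lambda_1$ has a bounded density, which gives the Kolmogorov bound. Finally $X_1\in A_N+\mathbb Z$, and $\E\operatorname{dist}(EN+\sigma N^{1/3}\Lambda_1,A_N+\mathbb Z)\to1/4$ by the Riemann--Lebesgue lemma. This gives the lower bound.
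\end{proof}

\section{Applications}\label{s:app}

\subsection{Interacting binomial variables}

\begin{proposition}\label{kraw}
Let $\beta>0$ and $B>2$. On the integers $0\le x_1<\dots<x_N\le\lfloor BN\rfloor$, let
\[
p(x)\propto\prod_{i<j}(x_j-x_i)^\beta\prod_i\binom{\lfloor BN\rfloor}{x_i}^{\beta/2}.
\]
Then Theorem \ref{main} holds for every $c_0<1$, and Corollary \ref{cor} holds with
\[
E=\frac B2-\sqrt{B-1},\qquad\sigma=\frac{(B-2)^{2/3}}{2(B-1)^{1/6}}.
\]
\end{proposition}

\begin{proof}
Here $\theta=1$ and $V_N(t)=-\frac12\log\binom{\lfloor BN\rfloor}t$. The conditions on $V_N$ follow from Stirling's formula. The measure $\mu$ does not depend on $\beta$. By \cite[Section 2]{BGG}, it has density
\[
\frac1\pi\operatorname{arccot}\frac{B-2}{2\sqrt{B-1-(t-B/2)^2}},\qquad|t-B/2|<\sqrt{B-1},
\]
and zero elsewhere. This gives $E$, $\sigma$ and the Lipschitz property of $T$. On $[0,E]$ the function $\V$ is strictly convex, with $\V(E)=\V'(E)=0$. So it is positive on $[0,E)$.
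\end{proof}

\subsection{Plancherel and Jack--Plancherel partitions}
In this subsection $n$ is the size of a partition. The Jack--Plancherel measure with parameter $\theta>0$ gives a partition $\lambda$ of $n$ the probability
\[
\frac{\theta^nn!}{\prod_{\square\in\lambda}(a(\square)+\theta l(\square)+1)(a(\square)+\theta l(\square)+\theta)},
\]
where $a$ and $l$ are the arm and leg lengths. The case $\theta=1$ is Example \ref{ex1}.

\begin{proposition}\label{jack}
Let $\beta=2\theta$ and $\varepsilon\in(0,2)$. There are couplings under which, w.o.p.,
\[
\max_{i\le(2-\varepsilon)\sqrt{n/\theta}}\Big|\lambda_i-\theta i-\sqrt{\theta n}\;\Omega\big((\theta/n)^{1/3}\Lambda_i\big)\Big|\le(\log n)^C .
\]
In particular, for large $n$,
\[
W_1\Big(\frac{\lambda_1-2\sqrt{\theta n}}{\theta^{5/6}n^{1/6}},\ \mathrm{TW}_\beta\Big)\le\frac{(\log n)^C}{n^{1/6}}.
\]
\end{proposition}

We use two known facts. First, w.o.p.\ $\lambda_1\le2e\sqrt{\theta n}$ and $\lambda$ has at most $2e\sqrt{n/\theta}$ rows \cite[Section 6]{Ful}. Second, Kerov's growth process \cite{Ker} is a Markov chain $(\lambda^{(k)})_{k\ge0}$ which adds one box at each step and has these measures as its marginals. If $\lambda$ has at most $N$ rows and $\ell_i=\lambda_i+\theta(N-i)$, the probability $p_i$ of adding the box to row $i$ is determined by
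\begin{equation}\label{kerov}
\sum_{i=1}^{N+1}\frac{p_i}{\zeta-\ell_i-\theta}=\frac1\zeta\prod_{i=1}^N\frac{\zeta-\ell_i}{\zeta-\ell_i-\theta}.
\end{equation}

\begin{proof}
\emph{Poisson size.} Put $\tau=\min(1,\theta)/10$ and $t_N=(\tau N)^2/\theta$, and let the size be Poisson with mean $t_N$. W.o.p.\ the diagram fits in an $N\times N$ box, and we condition on this. Evaluating the hook products row by row gives the mass function
\[
\mathrm{const}\cdot\prod_{i<j}w(\ell_i-\ell_j)\prod_{i}\frac{(\tau N)^{2\ell_i}}{\Gamma(\ell_i+1)\Gamma(\ell_i+\theta)},
\]
with $w$ as in \eqref{jackw}. We check the Assumption for $X_i=-\ell_i$, working in the variable $x=\ell/N\in[0,1+\theta]$. Stirling's formula gives the conditions on $V_N$, with $\theta V(x)=x\log(x/\tau)-x$.

Let $\mu$ have density $1/\theta$ on $[0,\theta-2\tau]$, density $(\pi\theta)^{-1}\arccos\frac{x-\theta}{2\tau}$ on the band $[\theta-2\tau,\theta+2\tau]$, and zero beyond. Integration by parts and the logarithmic potential of the arcsine law give
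\begin{equation}\label{sc}
\mathcal G(\zeta):=\zeta^{-1}e^{\theta G(\zeta)}=\frac2{\zeta-\theta+\sqrt{(\zeta-\theta)^2-4\tau^2}} .
\end{equation}
We have $|\tau\mathcal G|\le1$, with equality only on the band. So $\theta\V'=-\log|\tau\mathcal G|$ vanishes on the band and is positive off it. Hence $\mu$ is the equilibrium measure, and (iii) holds after reflection.

The mass of $\mu$ above $\theta+2\tau\cos\vartheta$ is $\frac{2\tau}{\pi\theta}(\sin\vartheta-\vartheta\cos\vartheta)$. Thus $T(u)=-\theta-\tau\,\Omega((\theta/\tau)^{2/3}u)$ until the end of the band is reached, and every $c_0<2\tau/\theta$ is allowed. Theorem \ref{main} gives the asserted coupling for the Poissonized measure, with $t_N$ in place of $n$.

\emph{Fixed size.} Let $N$ be the largest integer with $t_N\le n-\sqrt n\log n$. Let $\Pi$ be Poisson with mean $t_N$, independent of the growth process. W.o.p.\ $0\le n-\Pi\le CNL$. The first part applies to $\lambda^{(\Pi)}$, with $\varepsilon/2$ in place of $\varepsilon$. Replacing $t_N$ by $n$ changes the approximating expression by $O(L)$. It remains to show that no row gains many boxes between the times $\Pi$ and $n$.

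Let $n-CNL\le k\le n$, and choose $N'$ with $|t_{N'}-k|\le CN'$. A Poisson variable with mean $t_{N'}$ equals $k$ with probability at least $c/N'$. By Lemma \ref{l:rig}, $\lambda^{(k)}$ is therefore w.o.p.\ rigid as a gas of $N'$ particles. The product in \eqref{kerov} equals $\exp\sum_i\int_{\ell_i}^{\ell_i+\theta}(\zeta-t)^{-1}dt$. For a rigid diagram and $\operatorname{Im}\zeta=m$, integration by parts shows that this exponent is $\theta G(\zeta/N')+O(1)$. By \eqref{sc}, the right side of \eqref{kerov} is then $O(1/N)$. Taking imaginary parts at $\zeta=\ell_i+\theta+\ii m$ gives $p_i\le Cm/N$ for every $i$.

So, until the first non-rigid diagram, the number of boxes that a given row gains in the last $CNL$ steps is dominated by a binomial variable with mean at most $CmL$. By Chernoff's bound, w.o.p.\ no row gains more than $m^2$ boxes. This proves the first claim. The second follows as in Corollary \ref{cor}, since $\Omega(u)=2-u+O(u^2)$.
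\end{proof}

\appendix
\section{Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{l:rig}]
For the Gaussian gas we use \cite[Corollaries 1.5 and 1.6]{BMP}, which hold for all $\beta>0$. The first implies that, w.o.p., $|X_i-\bar x_i|\le L^2(N/\min(i,N+1-i))^{1/3}$ for $L^2\le i\le N-L^2$. The second bounds the probability of a particle farther than $rN^{1/3}$ from $[-2N,2N]$ by $C\exp(-cr^{3/4})$, for $r\le N^{2/3}$. Together they give the lemma.

Now consider a lattice gas, and write $p\propto e^{-\beta\mathcal H}$. The interval $[A_N,B_N+\theta]$ is tiled by the \emph{rods} $[X_i,X_i+\theta]$ and by \emph{holes} of length one. A configuration is thus a word in two letters. Moving the letter in one given position to another given position is a bijection of the state space. Any fixed bijection lowers $\mathcal H$ by more than $L^2$ with probability at most $e^{-\beta L^2}$. So w.o.p.\ none of these $O(N^2)$ moves does, and we assume this.

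\emph{Rods and holes.} Let $\varrho_X$ equal $1/\theta$ on the rods and $0$ elsewhere. On $J=[A_N,B_N]\cap[AN,BN]$ put
\[
\mathcal U(t)=V_N(t)-\int\log|t-t'|\,\varrho_X(t')\,dt' .
\]
By (ii), $V_N'=O(L)$. So $\mathcal U$ changes by $O(L)$ over bounded distances. We claim that
\begin{equation}\label{key}
\mathcal U(t)\le\mathcal U(t')+CL^2
\end{equation}
whenever $t$ is within bounded distance of a rod and $t'$ of a hole.

Suppose the rod is to the left of the hole; the other case is symmetric. Let $I$ index the rods strictly between them, and put
\[
F=\sum_{i\in I}\Big(V_N'(X_i)-\sum_{j\notin I}\frac1{X_i-X_j}\Big).
\]
We have $\log w(r)=\beta\log r+O(r^{-2})$ on $[\theta,\infty)$, and the particles are $\theta$-separated. Hence $\sum_{i\in I,j\notin I}(X_i-X_j)^{-2}=O(L)$. By (ii), the second-order terms coming from $V_N$ under a bounded shift of $I$ also sum to $O(L)$.

Moving the hole next to the rod shifts $I$ by $1$, and changes $\mathcal H$ by $F+O(L)$. Moving the rod next to the hole shifts $I$ by $-\theta$, and changes $\mathcal H$ by $-\theta F+\mathcal U(t')-\mathcal U(t)+O(L)$. Both changes are at least $-L^2$. Adding $\theta$ times the first to the second proves \eqref{key}.

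\emph{The potential.} Let $\nu=\varrho_X\,dt-\mu_N$, and write $P_\nu(z)=-\int\log|z-t|\,\nu(dt)$. On $J$,
\begin{equation}\label{UP}
\mathcal U(t)=N\V(t/N)+P_\nu(t)+\mathrm{const}+O(L).
\end{equation}
Restrict $\nu^+$ and $\nu^-$ to $J$, and scale down the heavier of the two so that their masses agree. Call the resulting signed measure $\nu_0$. Then $\nu-\nu_0$ has bounded density and bounded total variation, so its potential is $O(L)$ for $|z|\le CN$.

The function $P_{\nu_0}$ is continuous on the Riemann sphere and vanishes at infinity. If $\nu_0\neq0$, the maximum principle shows that it attains its maximum on $\operatorname{supp}\nu_0^+$ and its minimum on $\operatorname{supp}\nu_0^-$. A point $t$ of the first set lies in a rod and has $\V(t/N)\ge0$. A point $t'$ of the second lies in a hole and has $\V(t'/N)\le0$. By \eqref{key} and \eqref{UP}, $P_{\nu_0}$ has oscillation $O(L^2)$. Therefore $|P_\nu|\le CL^2$ on $\operatorname{supp}\nu$. Since $\nu$ has total mass zero, this bound holds on all of $\mathbb C$.

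\emph{The counting function.} The function $\mathcal P(z)=\int\log(z-t)\,\nu(dt)$ is analytic in the upper half-plane, with real part $-P_\nu$. Hence $|\mathcal P'(z)|\le CL^2/\operatorname{Im}z$. As $\mathcal P(t+\ii N^3)=O(1)$, we get $\mathcal P(t+\ii)=O(L^3)$. Since $\nu$ has bounded density, $\operatorname{Im}\mathcal P(t+\ii)=\pi\nu((t,\infty))+O(L)$. So the discrepancy of the counting function is $O(L^3)$, which is less than $m/2$.

\emph{The edge.} For small $\varepsilon$, the density of $\mu$ is below $1/(2\theta)$ on $[E,E+\varepsilon]$. By the discrepancy bound there is a hole in $[EN,(E+\varepsilon)N]$, where $\V(\cdot/N)=0$. By \eqref{key} and \eqref{UP}, $N\V(t/N)\le CL^2$ at the point $t\in J$ closest to $X_1$. By (iii) and \eqref{sqrt}, $\V(t)\ge c(E-t)^{3/2}$ on $[A,E]$. Hence $X_1\ge EN-CL^{4/3}N^{1/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:force}]
Treat separately the indices with $|j-i|<4m$ and the others. By \eqref{rig},
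\[
\sum_{j\notin I}(x_i-x_j)^{-2}\le Cm/\eta^2+C/g_i^2\le Cm/\eta^2 .
\]
For $|t|\le\eta/2$, this and the conditions on $w$ and $V_N$ give
\[
\F_i(t)=\beta\sum_{j=1}^N\frac1{x_i+\ii\eta-x_j}-\beta V'\Big(\frac{x_i+\ii\eta}N\Big)+O(m/\eta).
\]
The function $t'\mapsto(x_i+\ii\eta-t')^{-1}$ has total variation $\pi/\eta$. By rigidity, the sum equals $G((x_i+\ii\eta)/N)+O(m/\eta)$. Finally $|x_i+\ii\eta-EN|\le C(i+m)g_i$, so \eqref{sqrt} bounds $|G-V'|$ at this point by $C\sqrt m/g_i\le Cm/\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:gap}]
Assume that $X$ is $m$-rigid. By \eqref{rig}, each window $(8ml,8ml+4m]$ with $l\ge1$ contains an index $b$ with $X_{b+1}-X_b\ge c_2g_b$, for a constant $c_2\in(0,1)$. Choose one in each window. Together with $0$, these indices delimit intervals $I=(a,b]$ of lengths between $4m$ and $12m$. Lemma \ref{l:force} applies, with $\eta=c_2g_b$, to each interval meeting $[1,n]$.

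Let $t=\lfloor\eta/m^4\rfloor$. Then $t\ge g_k/m^5$ for all $k\in I$. Define an integer vector $v$ by $v_i=t(i-a)$ on $I$ and $v_i=0$ elsewhere. The configuration $X+v$ is in the state space. By Lemma \ref{l:force}, the potential and the interactions with particles outside $I$ change $\log p$ by $O(m\cdot mt\cdot m/\eta)=o(1)$. By \eqref{rep}, no interaction weight inside $I$ decreases, and each gap of size at most $t$ gains a factor at least $e^{\beta/3}$. If there are more than $m/2$ such gaps, then
\[
p(X+v)\ge e^{\beta m/6-1}p(X).
\]
For a fixed $v$ this event has probability at most $e^{1-\beta m/6}$, because $\E[p(X+v)/p(X)]\le1$. The vector $v$ depends only on $(a,b)$, so a union bound over at most $N^2$ pairs finishes the proof.
\end{proof}

\end{document}
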